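# A linear order with copies in exactly the nonzero Turing degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a linear order that has no computable copy but has a copy computable from every noncomputable set. This answers a question of Downey. It follows that the non-low degrees also form the spectrum of a linear order. The same method gives a family of sets, closed under finite differences, that can be enumerated by exactly the noncomputable sets. This answers a question of Harrison-Trainor and yields a direct sum of subgroups of ℚ with copies in exactly the nonzero degrees.

## 1. Introduction

The *spectrum* of a countable structure is the set of Turing degrees of its copies with domain ω. For the structures considered here it is closed upwards, by Knight's theorem [11], so it suffices to ask which sets compute a copy. Slaman [15] and Wehner [16] showed that the nonzero degrees form a spectrum. Downey asked whether they form the spectrum of a linear order (see [3, 13]).

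### Previous results

For linear orders, the following was known.

- Jockusch and Soare [9] showed that every nonzero c.e. degree contains a linear order with no computable copy.
- R. Miller [13] constructed a single linear order with no computable copy and with a copy in every nonzero $\Delta^0_2$ degree. Downey observed that it has a copy in every hyperimmune degree (see [7]).
- Frolov, Harizanov, Kalimullin, Kudinov and Miller [5] showed that the non-low$_n$ degrees form the spectrum of a linear order for each $n\ge2$. They left open $n=1$, as well as $n=0$, which is Downey's question.
- Greenberg, Montalbán and Slaman [8] realized the non-hyperarithmetic degrees as the spectrum of a linear order.

For torsion-free abelian groups, Melnikov [12] realized the non-low degrees. In October 2026, Crittenden and Harrison-Trainor [1] realized the nonzero degrees, using ideas from the Paolini–Shelah proof of Borel completeness. They record that the case of linear orders is still unsolved, with [13] the best progress. They also record as open Harrison-Trainor's question whether there is a Slaman–Wehner family closed under finite differences.

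### New results

**Theorem A.** There is a linear order $L$ such that a set $X$ computes a copy of $L$ if and only if $X$ is noncomputable.

**Corollary B.** For every $n\ge0$, the set $\{\mathbf d:\mathbf d^{(n)}>\mathbf 0^{(n)}\}$ is the spectrum of a linear order.

A set $X$ *enumerates* a family of subsets of ω if the family is the set of terms of a uniformly $X$-c.e. sequence.

**Theorem C.**

1. There is a family of subsets of ω, closed under finite differences, that $X$ enumerates if and only if $X$ is noncomputable.
2. There is a direct sum of subgroups of $(\mathbb Q,+)$ whose spectrum is the set of nonzero degrees.

### Method

Our method resembles a device of Gao, Jain, Khoussainov, Li, Melnikov, Seidel and Stephan [6, §3]. They present a subgroup of ℚ from an approximation to its generators. When a generator turns out to be wrong, they *recycle* it: they turn it into an integer, which the group contains anyway, chosen to respect all commitments made so far.

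We recycle whole components of a structure. Each component has a level, and a wrongly guessed component can be turned into any component of higher level. An oracle can therefore list *all* the right components as soon as it can supply *some* right components of arbitrarily high level. The final structure does not record which ones were supplied. Different oracles can thus use unrelated methods and still build the same structure. Our procedures depend nonuniformly on $X$.

Several ingredients are older. The markers, and the diagonalization in Case 1 of Lemma 2, are modelled on [9, 13]. The use of undominated functions follows [2, 10]. Case 3 of Lemma 2 is a form of Wehner's argument [16].

## 2. Conventions and tools

We write η for the order type of ℚ, ζ for that of ℤ, and $K^*$ for the reverse of $K$. For a nonempty countable set $\mathcal K$ of countable order types, the *shuffle* $\mathrm{Sh}(\mathcal K)$ is $\sum_{q\in\mathbb Q}K_q$, where each $K_q\in\mathcal K$ and each member of $\mathcal K$ occurs for a dense set of $q$. It is unique up to isomorphism. A copy can be computed uniformly from any list, possibly with repetitions, of copies of the members of $\mathcal K$.

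A $\Pi^0_2(X)$ statement can be put uniformly in the form "$W_i^X$ is infinite". We say that it *fires* whenever $W_i^X$ gains an element. It is true exactly when it fires infinitely often.

We use two published results, in relativized form.

**Miller–Martin [14].** If $Z<_TY\le_TZ'$, then $Y$ computes a strictly increasing function $f$ such that, for every total $Z$-computable $h$, we have $f(k)>h(k)$ for infinitely many $k$.

**Downey–Knight [4].** Let $(\eta+2+\eta)\cdot K$ be obtained by replacing each point of $K$ by $\eta+2+\eta$. Then $X$ computes a copy of $(\eta+2+\eta)\cdot K$ if and only if $X'$ computes a copy of $K$.

We also need a standard normal form.

**Lemma 1.**

(a) For every $\Sigma^0_3(X)$ predicate $R(x)$ there is, uniformly, a $\Pi^0_2(X)$ predicate $P(x,w)$ that holds for exactly one $w$ if $R(x)$ holds, and for no $w$ otherwise. We call this $w$ *the witness* of $R(x)$.

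(b) Let $g$ be partial $\emptyset''$-computable. Uniformly in $x$, there is a computable sequence $j_0,j_1,\dots$ with the following properties. If $g(x){\uparrow}$, every number occurs finitely often. If $g(x){\downarrow}$, exactly one number occurs infinitely often, and it has the form $\langle g(x),w\rangle$.

*Proof.* (a) Fix a machine with oracle $\{i:W_i^X\text{ is infinite}\}$ that halts on $x$ exactly when $R(x)$ holds. Let $P(x,w)$ say that $w$ codes a halting run on $x$, including the oracle answers and a number $s_i$ for each query $i$ answered "finite", such that:

- $W_i^X$ is infinite for each query $i$ answered "infinite";
- each $s_i$ is the least stage with $W^X_{i,s_i}=W_i^X$.

This is $\Pi^0_2(X)$, and only the true halting run, with its correct numbers $s_i$, satisfies it.

(b) Apply (a) to "$g(x)=y$". At stage $s$, list $s$, and also list every $\langle y,w\rangle\le s$ for which $P(x,y,w)$ fires at that stage. ∎

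## 3. Avoiding one computable order

Let
$$\mathcal C=\{k+\omega^*:k<\omega\}\cup\{\omega+k:k<\omega\}\cup\{\omega+\omega^*\}.$$
Fix the obvious uniformly computable list $C_0,C_1,\dots$ of these types.

An infinite order $V$ has type in $\mathcal C$ exactly when every point has finitely many predecessors or finitely many successors. Its type is then determined by the number $\lambda(V)\le\omega$ of points with finitely many predecessors and the number $\rho(V)\le\omega$ of points with finitely many successors.

For computable $V$ and finite $k$, the statement $\lambda(V)\ge k$ says that $V$ has an initial segment of size $k$, so it is $\Sigma^0_2$. The same holds for ρ. Consequently, for computable orders $V$ on ω,
$$\text{“}V\cong C_c\text{” is }\Pi^0_3\text{, uniformly in }c\text{ and an index for }V.\tag{1}$$

**Lemma 2.** Let $g(e,n)$ be a partial $\emptyset''$-computable function whose values are indices of computable linear orders $V_{e,n}$ on ω. Let $X$ be noncomputable. There are uniformly $X$-computable orders $D_{e,n}$, defined for all $e,n$ and all with types in $\mathcal C$, and a $\Sigma^0_3(X)$ set $\mathrm{Bad}\subseteq\omega^2$, such that:

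1. if $(e,n)\notin\mathrm{Bad}$ and $g(e,n){\downarrow}$, then $D_{e,n}\not\cong V_{e,n}$;
2. for each $e$, there are infinitely many $n$ with $(e,n)\notin\mathrm{Bad}$.

*Proof.* There are three cases. In the first two we take $\mathrm{Bad}=\emptyset$ and work uniformly in $(e,n)$, which we drop from the notation.

In those two cases we build $D$ in steps. The current finite order is divided by a *cut* into a left side and a right side. The *position* of the cut is the number of points on its left. At each step we may move the cut, and we then insert new points at the cut. A point gains no predecessors while it is on the left, and no successors while it is on the right. So if every point eventually stays on one side, the type of $D$ lies in $\mathcal C$.

**Case 1: $X\le_T\emptyset'$.**

Take $f\le_TX$ from the Miller–Martin theorem with $Z=\emptyset$. Take $(j_t)$ from Lemma 1(b).

Define a total computable function $p(j,a,b,s)$, nondecreasing in $s$, as follows. Treat the first coordinate of $j$ as an index for an order, and simulate that order for $s$ steps. Let $v$ be the first point seen to have at least $a$ predecessors and more than $b$ successors. Output the number of predecessors of $v$ seen so far, or $0$ if no $v$ has appeared.

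At the start of step $t$, the points of $D$ are the numbers $0,\dots,t-1$. Consider the cut positions that leave every point numbered below $j_t$ on its present side. They form a nonempty interval $[a_t,\,t-b_t]$. Move the cut to position
$$\pi_t=\max\{a_t,\ \min\{p(j_t,a_t,b_t,f(t)),\ t-b_t\}\}.$$
Insert the point $t$ at the cut, on the right side.

A point $x$ can change sides only at steps with $j_t\le x$. If $g{\uparrow}$, there are finitely many such steps, so the type of $D$ is in $\mathcal C$.

Suppose $g{\downarrow}$, and let $j$ be the number that occurs infinitely often. Choose $t^*>j$ such that $j_t\ge j$ for all $t\ge t^*$. Call a step $t\ge t^*$ *true* if $j_t=j$.

From step $t^*$ on, no point numbered below $j$ changes sides, and all insertions take place in the same gap determined by those points. Hence $a_t$ and $b_t$ have constant values $a$ and $b$ on true steps. It follows that $\pi_t$ is nondecreasing along the true steps.

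We check that every point $x$ eventually stays on one side. After some time, only true steps can change its side. Suppose that $x$ is on the left at the end of a later true step $t$. It has fewer than $\pi_t$ predecessors and gains none before the next true step $t'$. Since $\pi_{t'}\ge\pi_t$, it remains on the left at $t'$, and by induction forever. If there is no such $t$, then $x$ eventually stays on the right. Thus the type of $D$ is in $\mathcal C$.

Since $V$ is infinite, the search defining $p(j,a,b,\cdot)$ finds a point $v$. There are two possibilities.

- *The point $v$ has exactly $q<\omega$ predecessors.* Then $q\ge a$, so $\pi_t=q$ at all large true steps. A point with exactly $q$ predecessors at such a step receives another one. Therefore no point of $D$ has exactly $q$ predecessors, and $D\not\cong V$.

- *The point $v$ has infinitely many predecessors.* List the true steps as $t_0<t_1<\cdots$. Let $h(k)$ be the least $s$ with $p(j,a,b,s)\ge t_k$. This is a total computable function, so $f(t_k)\ge f(k)>h(k)$ for infinitely many $k$. At each such step $\pi_{t_k}=t_k-b$, which puts every point that already has more than $b$ successors on the left. Hence every point of $D$ with more than $b$ successors ends on the left and has finitely many predecessors. The point $v$ shows that this fails in $V$. So $D\not\cong V$.

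**Case 2: $X\le_T\emptyset''$ and $X\not\le_T\emptyset'$.**

Here $\emptyset'<_TX\oplus\emptyset'\le_T\emptyset''$. Take $f\le_TX\oplus\emptyset'$ from the Miller–Martin theorem with $Z=\emptyset'$.

Since $\emptyset''$ is c.e. in $\emptyset'$, there is a total $\emptyset'$-computable sequence $(g_t)$ that converges to $g$ if $g{\downarrow}$. Fix a $\emptyset'$-enumeration of the $\Sigma^0_2$ predicate expressing "the order with index $i$ has an initial segment of size $k$". Let $v_t$ be the largest $k\le t$ enumerated for $i=g_t$ by stage $t$, or $0$ if there is none. The sequence $(v_t)$ is $\emptyset'$-computable. If $g{\downarrow}$, it is eventually nondecreasing, with limit $\lambda(V)$.

Put
$$H=\{k:\exists t\ge f(k)\ \ v_t=k\}.$$
This set is $\Sigma^0_2(X)$. Let $u$ be the least number outside $H$, with $u=\omega$ if there is none.

If $g{\downarrow}$, then $u\ne\lambda(V)$. Indeed, if $\lambda(V)$ is finite, it belongs to $H$. If $\lambda(V)=\omega$, choose $t^*$ beyond which $(v_t)$ is nondecreasing, and let $h(k)$ be the least $t\ge t^*$ with $v_t>k$. Then $h\le_T\emptyset'$, so $f(k)>h(k)$ for some $k$. This $k$ is outside $H$, so $u$ is finite.

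It remains to build $D\cong u+\omega^*$. As in Lemma 1(b), there is an $X$-computable sequence $(k_t)$ in which $k$ occurs infinitely often exactly when $k\notin H$. Thus $\liminf k_t=u$. At step $t$, if the position of the cut exceeds $k_t$, move it to $k_t$. Then insert two points at the cut, one on each side.

No point moves from right to left, so every point eventually stays on one side. The points that end on the right have type $\omega^*$. If $q<u$, then eventually $k_t>q$ at every step, and the left side acquires at least $q+1$ permanent points. If $u$ is finite, the left side is cut to size at most $u$ infinitely often. So the points that end on the left have type $u$, as required.

**Case 3: $X\not\le_T\emptyset''$.**

Let $D_{e,n}$ be ω if $n\in X$, and $\omega^*$ otherwise. Put
$$\mathrm{Bad}=\{(e,n):g(e,n){\downarrow}\text{ and }(V_{e,n}\text{ has a least element}\iff n\in X)\}.$$
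This set is c.e. in $X\oplus\emptyset''$, hence $\Sigma^0_3(X)$. Property 1 is immediate. If property 2 failed for some $e$, then $\emptyset''$ could decide whether $n\in X$, for all large $n$, by computing $g(e,n)$ and asking whether $V_{e,n}$ has a least element. This contradicts the case assumption. ∎

## 4. The linear order

### 4.1 Components

Define the *markers*
$$Q_i=2+\eta+(i+2)+\eta+2.$$
An *occurrence* of $Q_i$ in an order is a convex subset isomorphic to $Q_i$. We code it by the tuple of its $i+6$ points outside the two copies of η. In a computable order, being such a tuple is a $\Pi^0_2$ property: certain pairs must be adjacent, and two closed intervals must be dense.

For $n\in\omega$ and $C\in\mathcal C$, put
$$I(n,C)=\omega^*+Q_{2n}+C+Q_{2n}+\omega,$$
$$N=\mathrm{Sh}(\{\zeta\}),\qquad E_n=\mathrm{Sh}\big(\{\zeta\}\cup\{I(n,C):C\in\mathcal C\}\big).$$
The *component of level $n$ with content $C$* is
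$$M(n,C)=E_0+\dots+E_{n-1}+N+I(n,C)+N.$$
We also put $M(\infty)=E_0+E_1+\cdots$.

The next lemma is the recycling step. A content placed at level $m$ can be absorbed into $E_m$ when a $\Sigma^0_3$ event occurs.

**Lemma 3.** Let $K_0,K_1,\dots$ be uniformly $X$-computable orders with types in $\mathcal C$, and let $Z\subseteq\omega$ be $\Sigma^0_3(X)$. Let $\ell=\min(\omega\setminus Z)$, with $\ell=\infty$ if $Z=\omega$. Uniformly in indices for these data, $X$ computes a copy of $M(\ell,K_\ell)$ if $\ell<\infty$, and a copy of $M(\infty)$ otherwise.

*Proof.* Let $K$ be an $X$-computable order on ω, and let $P$ be a $\Pi^0_2(X)$ statement. Let $K'$ be the restriction of $K$ to those $x$ such that $P$ fires more than $x$ times. The order $\omega^*+K'+\omega$ has an infinite $X$-c.e. domain, so uniformly it has an $X$-computable copy. Its type is $\omega^*+K+\omega$ if $P$ holds, and ζ otherwise.

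The statements $m<\ell$ and $m\le\ell$ are $\Sigma^0_3(X)$, so Lemma 1(a) applies to them. Regard ω as a subset of ℚ. Partition $\mathbb Q\setminus\omega$ computably into dense sets $S_*$ and $S_{w,c}$, for $w,c\in\omega$. By the first paragraph, $X$ uniformly computes orders $B_{m,q}$ as follows.

- For $q\in S_*$, the order $B_{m,q}$ is ζ.
- For $q\in S_{w,c}$, it is $I(m,C_c)$ if $w$ is the witness of $m<\ell$, and ζ otherwise.
- For $q=w\in\omega$, it is $I(m,K_m)$ if $w$ is the witness of $m\le\ell$, and ζ otherwise.

Let $B_m=\sum_{q\in\mathbb Q}B_{m,q}$.

If $m<\ell$, every summand is ζ or some $I(m,C)$, and each of these types occurs densely. So $B_m\cong E_m$. If $m=\ell$, exactly one summand differs from ζ, and $B_m\cong N+I(m,K_m)+N$. If $m>\ell$, then $B_m\cong N$.

Since $N+N+\cdots\cong N$, the order $\sum_mB_m$ is as required. ∎

### 4.2 Definition of $L$

Let $A_e$ be the linear order on ω decided by the $e$-th program, if that program decides one. Otherwise let $A_e=(\omega,<)$. The oracle $\emptyset''$ computes an index for $A_e$ from $e$.

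An *$e$-frame* in an order is a pair consisting of an occurrence of $Q_{4e+1}$ and an occurrence of $Q_{4e+3}$ entirely to its right, with no occurrence of $Q_{4e+3}$ between them. Its *interior* is the set of points strictly between the two occurrences.

The numbers that do not code $e$-frames in $A_e$ form a set that is c.e. in $\emptyset''$, uniformly in $e$. Let $\gamma(e,n)$ be the least number not enumerated into this set within $n$ steps. Then γ is total and $\emptyset''$-computable. Call $n$ *$e$-stable* if $\gamma(e,n)$ codes an $e$-frame in $A_e$. This is a $\Pi^0_3$ property, and:

- if $A_e$ has no $e$-frame, no $n$ is $e$-stable;
- if $A_e$ has an $e$-frame, all large $n$ are $e$-stable;
- if $n$ is $e$-stable, $\gamma(e,n)$ is the least code of an $e$-frame in $A_e$.

Define a partial $\emptyset''$-computable function $g(e,n)$ as follows. If $\gamma(e,n)$ codes a pair of nonempty tuples, search the part of $A_e$ strictly between them for two disjoint occurrences of $Q_{2n}$ with infinitely many points between them. For the first pair found, let $g(e,n)$ be an index for a copy $V_{e,n}$, with domain ω, of the interval strictly between these occurrences. In all other cases $g(e,n)$ is undefined.

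Say that $C\in\mathcal C$ is *permitted at $(e,n)$* unless $g(e,n){\downarrow}$ and $V_{e,n}\cong C$. If $A_e$ has an $e$-frame, let
$$\mathcal F_e=\{M(n,C):n\text{ is }e\text{-stable and }C\text{ is permitted at }(e,n)\}.$$
Otherwise let $\mathcal F_e=\{M(\infty)\}$. In either case $\mathcal F_e$ is nonempty. Finally, put
$$L=\sum_{e\in\omega}\mathrm{Sh}\big(\{Q_{4e+1}+M+Q_{4e+3}:M\in\mathcal F_e\}\big).\tag{2}$$

### 4.3 There is no computable copy

**Lemma 4.** The only occurrences of markers in $L$ are those displayed in its definition.

*Proof.* Call a point *loose* if it has no immediate predecessor and no immediate successor. The points in the η-parts of displayed markers are loose. Every other point lies in a convex piece of type ζ, ω, $\omega^*$, $2+C+2$ with $C\in\mathcal C$, or a finite type of size at least 2. Such a point is not loose.

In any occurrence of a marker, each η-part consists of loose points and is an open interval whose two endpoints are not loose. It is therefore a maximal convex set of loose points. Hence it is an η-part of a displayed marker.

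Any two distinct displayed markers have infinitely many points between them. Indeed, each displayed marker is followed directly by some $C\in\mathcal C$, by ω, or by a nonempty interval with no least element. The two η-parts of an occurrence have only finitely many points between them, so they belong to the same displayed marker. The occurrence is then that marker. ∎

Suppose that $A_e\cong L$. By Lemma 4, $A_e$ has $e$-frames, and their interiors are copies of members of $\mathcal F_e$. The interior of the frame with least code is therefore a copy of some $M(n,C)$, where $n$ is $e$-stable and $C$ is permitted at $(e,n)$.

Since $n$ is $e$-stable, $\gamma(e,n)$ codes this very frame. Its interior contains exactly two occurrences of $Q_{2n}$, and the interval between them has type $C$. So $g(e,n){\downarrow}$ and $V_{e,n}\cong C$. This contradicts the fact that $C$ is permitted. Hence $L$ has no computable copy.

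### 4.4 Every noncomputable set computes a copy

Let $X$ be noncomputable. Apply Lemma 2 to $g$ and $X$, obtaining $D_{e,n}$ and $\mathrm{Bad}$. By (2), it suffices to give an $X$-computable list of copies of exactly the members of $\mathcal F_e$, uniformly in $e$.

By (1), "$C_c$ is permitted at $(e,n)$" is the disjunction of a $\Pi^0_3$ statement and a $\Sigma^0_3$ statement, so it is $\Sigma^0_4$. Fix a $\Sigma^0_3$ predicate $F$ such that
$$C_c\text{ is permitted at }(e,n)\iff\exists w\ \neg F(e,n,c,w).$$

For each triple $(n,c,w)$, apply Lemma 3 to the following data. Let $K_n=C_c$, and let $K_m=D_{e,m}$ for $m\ne n$. Let $Z$ consist of those $m$ for which at least one of the following holds:

- $m<n$;
- $m$ is not $e$-stable;
- $m=n$ and $F(e,n,c,w)$;
- $m>n$ and $(e,m)\in\mathrm{Bad}$.

The set $Z$ is uniformly $\Sigma^0_3(X)$. Call the resulting order $M_{e,n,c,w}$.

If $A_e$ has no $e$-frame, then $Z=\omega$ for every triple. Every listed order is then $M(\infty)$, as required. Now suppose that $A_e$ has an $e$-frame.

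*Every listed order belongs to $\mathcal F_e$.* All large $m$ are $e$-stable, and infinitely many satisfy $(e,m)\notin\mathrm{Bad}$. So $\ell=\min(\omega\setminus Z)$ exists, is $e$-stable, and is at least $n$. If $\ell=n$, then $F(e,n,c,w)$ fails, so $K_\ell=C_c$ is permitted at $(e,\ell)$. If $\ell>n$, then $(e,\ell)\notin\mathrm{Bad}$, so $K_\ell=D_{e,\ell}$ is permitted at $(e,\ell)$ by Lemma 2. In both cases $M_{e,n,c,w}\cong M(\ell,K_\ell)\in\mathcal F_e$.

*Every member of $\mathcal F_e$ is listed.* Suppose $n$ is $e$-stable and $C_c$ is permitted at $(e,n)$. Choose $w$ with $\neg F(e,n,c,w)$. Then $\ell=n$, and $M_{e,n,c,w}\cong M(n,C_c)$.

This proves Theorem A. ∎

### 4.5 Proof of Corollary B

The proof of Theorem A relativizes to any set $Z$. It gives an order $L^Z$ that has no $Z$-computable copy but has a $Y$-computable copy for every $Y>_TZ$.

Take $Z=\emptyset^{(n)}$, and apply the operation $K\mapsto(\eta+2+\eta)\cdot K$ to $L^Z$ a total of $n$ times. By the Downey–Knight theorem, $X$ computes a copy of the result exactly when $X^{(n)}$ computes a copy of $L^Z$. This holds exactly when $X^{(n)}>_T\emptyset^{(n)}$. ∎

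## 5. Finite differences and subgroups of ℚ

We now prove Theorem C. Write $=^*$ and $\subseteq^*$ for equality and inclusion up to finite sets. Every c.e. set $V$ below comes with an index, and hence with an enumeration by finite sets $V_s$.

### 5.1 Avoiding one c.e. set

Fix a uniformly computable array of sets $X^a_s$ such that every $\Delta^0_2$ set is $\lim_sX^a_s$ for some $a$. For example, take the stage-$s$ approximation to the $a$-th Turing functional with oracle $\emptyset'$, with default value $0$.

Given $a$ and a c.e. set $V$, let $\tau_x$ be the binary string $X^a_x{\upharpoonright}|V_x|$. Put
$$U(a,V)=\{x:\tau_x\text{ is a proper initial segment of }\tau_y\text{ for some }y\in V\}.$$
This set is uniformly c.e. Call $a$ *good* if $V\setminus U(a,V)$ is infinite for every index of an infinite c.e. set $V$. Goodness is a $\Pi^0_3$ property.

**Lemma 5.** Suppose that $X=\lim_sX^a_s$ is noncomputable. Then $a$ is good. Moreover, uniformly in $V$, there is an $X$-c.e. set $U^X(V)$ that equals $U(a,V)$ if $V$ is infinite, and is cofinite if $V$ is finite.

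*Proof.* Put $U^X(V)=U(a,V)\cup\{x:\tau_x\text{ is an initial segment of }X\}$.

If $V$ is finite, the lengths of the strings $\tau_x$ are bounded. So $\tau_x$ is an initial segment of $X$ for all large $x$, and $U^X(V)$ is cofinite.

Suppose $V$ is infinite. Then $|\tau_y|\to\infty$ and $\tau_y\to X$ pointwise. Every initial segment of $X$ is thus properly extended by $\tau_y$ for all large $y\in V$. Hence $U^X(V)=U(a,V)$.

If $V\setminus U(a,V)$ were finite, we could start from a large $x_0\in V$ and compute $x_0<x_1<\cdots$ in $V$ with each $\tau_{x_{i+1}}$ properly extending $\tau_{x_i}$. The union of these strings would be $X$, so $X$ would be computable. Therefore $a$ is good. ∎

### 5.2 The family

A *region* is a triple $r=(e,J,w)$ with $e,w\in\omega$ and $J\subseteq\{0,\dots,e\}$. It is *active* if $w$ is the witness of the $\Sigma^0_3$ statement "no $a\le e$ outside $J$ is good". Being active is $\Pi^0_2$. For each $e$ there are finitely many active regions. In one of them, $J$ is exactly the set of good $a\le e$.

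Identify ω computably with the set of tuples $(r,n,k,x)$, where $r$ is a region, $n,x\in\omega$ and $k\in\{0,1,2\}$. The *column* $(r,n,k)$ of a set $S$ is $\{x:(r,n,k,x)\in S\}$.

Let $(Y^e_i)_{i\in\omega}$ be the $e$-th uniformly c.e. sequence of sets. For $r=(e,J,w)$, define a c.e. set $V^r$ as follows. At stage $s$, find the least $\langle i,b\rangle$ such that column $(r,0,0)$ of $Y^e_{i,s}$ has at most $b$ elements, and enumerate $Y^e_{i,s}$ into $V^r$. If some pair is never refuted, the least such pair is eventually chosen at every stage. Hence:

> (3) If some $Y^e_i$ has finite column $(r,0,0)$, then $V^r=^*Y^e_i$ for one such $i$.

Write $V(r,n,k)$ for column $(r,n,k)$ of $V^r$. Fix a partial $\emptyset'$-computable function $d(r,n)$ that returns some $k\in\{0,1\}$ with $V(r,n,k)$ finite if there is one, and diverges otherwise.

For $n\ge1$, the set of *region $r$, level $n$ and content $(B_0,B_1,B_2)$* has the following columns:

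- column $(r,m,k)$ is empty for $m<n$;
- column $(r,n,k)$ is $B_k$;
- every other column, including those of other regions, is ω.

Within one region, every set of higher level is contained in every set of lower level. We use three kinds of content, each with a condition under which it is *admitted*.

| Kind | Content | Admitted |
|---|---|---|
| (a), for $k\in\{0,1\}$ | $B_k=\emptyset$, the other two equal to ω | unless $d(r,n){\downarrow}=k$ |
| (b) | $(\omega,\omega,\omega)$ | unless $r$ is active and $n$ is least with $V(r,n,2)$ infinite |
| (c), for $a\in J$ | $(\omega,\omega,U(a,V(r,n,2)))$ | if $V(r,n,2)$ is infinite |

Call these sets *basic*. They are uniformly c.e. in their descriptions, and admission is a $\Sigma^0_3$ property of descriptions. In each region, kind (b) is admitted at all levels but at most one.

Let $\mathcal S$ be the family of all sets that differ finitely from an admitted basic set.

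**Lemma 6.** No uniformly c.e. sequence $(Y_i)$ has both of these properties:

1. every member of $\mathcal S$ differs finitely from some $Y_i$;
2. every $Y_i$ differs finitely from the intersection of a nonempty finite subfamily of $\mathcal S$.

*Proof.* Suppose that $(Y^e_i)$ has both properties. Take the active region $r=(e,J,w)$ in which $J$ is the set of good $a\le e$. By property 1, some $Y^e_i$ has finite column $(r,0,0)$. By (3) and property 2, $V(r,0,0)$ is finite and
$$V^r=^*S_1\cap\dots\cap S_t$$
for some admitted basic sets $S_j$. At least one $S_j$ must have region $r$. Let $n$ be the largest level among those of region $r$, and call the $S_j$ of region $r$ and level $n$ the *top* sets.

Then $V(r,m,k)$ is finite for all $m<n$. Also $V(r,n,k)$ differs finitely from the intersection of the entries $B_k$ of the top sets.

Suppose some top set has kind (a). Then $d(r,n)$ converges to some $k\in\{0,1\}$ with $V(r,n,k)$ finite. Each entry $B_k$ is $\emptyset$ or ω, so some top set has $B_k=\emptyset$. That set is not admitted, a contradiction.

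So all top sets have kind (b) or (c). If $V(r,n,2)$ is finite, kind (c) is not admitted. All top sets then have kind (b), which gives $V(r,n,2)=^*\omega$, a contradiction.

If $V(r,n,2)$ is infinite, then $n$ is least with this property, so kind (b) is not admitted. Hence $V(r,n,2)\subseteq^*U(a,V(r,n,2))$ for some $a\in J$. This contradicts the goodness of $a$. ∎

**Lemma 7.** Every noncomputable $X$ enumerates $\mathcal S$.

*Proof.* We first construct uniformly $X$-c.e. sets $T(r,n)$, each differing finitely from an admitted basic set of region $r$ and level greater than $n$.

*Suppose $X\not\le_T\emptyset'$.* Let $\ell$ be the least $m>n$ for which "$d(r,m){\downarrow}=X(m)$" fails. It exists, since otherwise $X\le_T\emptyset'$. The basic set of region $r$, level $\ell$ and kind (a) with $k=X(\ell)$ is admitted. Its column $(r,m,k)$ is ω if
$$\ell<m,\quad\text{or}\quad \ell\le m\text{ and }k\ne X(m),$$
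and is empty otherwise.

This condition is uniformly $\Pi^0_2(X)$. Each time it fires, put the next number into column $(r,m,k)$ of $T(r,n)$. Fill all columns of other regions. The condition fails for only finitely many columns, and each of those receives finitely many elements. So $T(r,n)$ is as required.

*Suppose $X\le_T\emptyset'$.* Fix $a$ with $X=\lim_sX^a_s$. By Lemma 5, $a$ is good. There are finitely many active regions $(e,J,w)$ with $e<a$. Fix $n_0$ such that kind (b) is admitted in all of them at every level at least $n_0$.

Now let $r=(e,J,w)$ be any region.

- If $a\notin J$, then $r$ is inactive or $e<a$. Let $T(r,n)$ be the set of region $r$, level $\max(n+1,n_0)$ and kind (b). It is admitted.
- If $a\in J$, let $T(r,n)$ have region $r$, level $n+1$ and content $(\omega,\omega,U^X(V(r,n+1,2)))$. If $V(r,n+1,2)$ is infinite, this is an admitted set of kind (c). Otherwise it differs finitely from the set of kind (b), which is then admitted.

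We now recycle wrong guesses into the sets $T(r,n)$. Take a description of a basic set $S$ of region $r$ and level $n$, and a number $z$. Enumerate $T(r,n)$, and also enumerate $S_s$ at each stage $s$ at which the statement "$z$ is the witness of the admission of $S$" fires.

If that statement is true, the result is $T(r,n)\cup S=^*S$, because $T(r,n)\subseteq^*S$. If it is false, the result differs finitely from $T(r,n)$. So every result lies in $\mathcal S$, and every admitted basic set appears up to a finite difference. Listing all finite variants of the results enumerates $\mathcal S$. ∎

Lemmas 6 and 7 prove part 1 of Theorem C.

### 5.3 The group

As in [6], we code sets by divisibility. Let $p_0,p_1,\dots$ be the primes, and put
$$G_S=\big\langle\, 1,\ 1/p_x\ (x\in S)\,\big\rangle\le\mathbb Q,\qquad G=\bigoplus_{S\in\mathcal S}\ \bigoplus_{j\in\omega}G_S.$$

Let $X$ be noncomputable, and let $(S_i)$ be an enumeration of $\mathcal S$ by $X$. Then $\bigoplus_{i,j}G_{S_i}$ is isomorphic to $G$. It is an $X$-c.e. subgroup of the computable group $\bigoplus_{i,j}\mathbb Q$, so it has an $X$-computable copy.

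For nonzero $y\in G$, let $\chi(y)=\{x:y\in p_xG\}$. Suppose that the nonzero coordinates of $y$ lie in summands $G_{S_1},\dots,G_{S_t}$. If $p_x$ divides no numerator or denominator of these coordinates, then $y\in p_xG$ exactly when $x$ belongs to every $S_j$. Hence
$$\chi(y)=^*S_1\cap\dots\cap S_t.$$
Moreover, $\chi(y)=S$ when $y$ is the element $1$ of a summand $G_S$.

In a computable copy of $G$, the sets $\chi(y)$ for $y\ne0$ would form a uniformly c.e. sequence with both properties in Lemma 6. So $G$ has no computable copy. This completes the proof of Theorem C. ∎
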